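# Preconditioners uniform in h and p, at FFT cost, for finite and boundary elements on simplices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct preconditioners for the standard simplicial finite element spaces of the de Rham complex, in a scale of norms that contains $H^s$ for $-1\le s\le1$, $H(\mathrm{curl})$, $H(\mathrm{div})$ and $H^{-1/2}(\mathrm{div})$. The condition number is bounded independently of the mesh size, the grading and the polynomial degree $p$. For $N$ unknowns, one application takes $O(N\log p)$ arithmetic operations and $O(N)$ storage. The main tool is an explicit isomorphism from $L^2$ to $H^\sigma$ on the simplex that preserves polynomial degree.

## 1. Results

Let $\Omega$ be a compact, connected, oriented polyhedral Lipschitz manifold of dimension $n\le3$, such as a domain, a closed surface or a screen. Let $\gamma=\emptyset$ or $\gamma=\partial\Omega$. Write $\|\cdot\|$ for $L^2$ norms, and $H\Lambda^k$ for the $k$-forms $u\in L^2$ with $du\in L^2$ and zero trace on $\gamma$. Put

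$$
\|u\|_{(1)}^2=\|u\|^2+\|du\|^2,\qquad 
\|u\|_{(0)}^2=\inf\{\|a\|^2+\|b\|^2:\ u=a+db,\ b\in H\Lambda^{k-1}\}. \tag{1}
$$

For $0\le\sigma\le1$, let $\mathcal H^\sigma$, with norm $\|\cdot\|_{(\sigma)}$, be the interpolation space between the two completions. This scale contains the usual energy spaces (see §2).

| Parameters | $\mathcal H^\sigma$ | Typical problem |
|---|---|---|
| $k=0$ | $[L^2,H^1_\gamma]_\sigma$ | Laplacian, fractional Laplacian, hypersingular operator |
| $k=n$, $\sigma=1-s$ | $[L^2,H^1_{\partial\Omega\setminus\gamma}]_s'$ | single layer and other operators of order $-2s$ |
| $n=3$, $k=1,2$, $\sigma=1$ | $H(\mathrm{curl})$, $H(\mathrm{div})$ | Maxwell and mixed problems |
| closed surface, $k=1$, $\sigma=\frac12$ | $H^{-1/2}(\mathrm{div})$ | electric field integral equation (EFIE) |

Let $\mathcal T$ be any conforming shape-regular simplicial mesh of $\Omega$. For $n=1$, assume that neighbours have comparable sizes. No further grading condition and no mesh hierarchy are assumed.

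For $p\ge1$ let $V_p^k=\mathcal P_p^-\Lambda^k(\mathcal T)\cap H\Lambda^k$. These are the Lagrange, Nédélec, Raviart–Thomas and discontinuous elements, and $V_1^k$ consists of the Whitney forms. We use the Bernstein–Whitney basis of [AFW] and put $N=p^n\,\#\mathcal T$.

A symmetric positive definite matrix $G$ is a *uniform preconditioner* if $u^\top G^{-1}u\simeq\|u\|_{(\sigma)}^2$ on $V_p^k$. Then $GA$ has bounded condition number for the Galerkin matrix $A$ of any bounded form on $\mathcal H^\sigma$ that is coercive, or uniformly inf-sup stable on $V_p^k$. Hidden constants depend only on $\Omega$, $\sigma$ and the shape regularity.

**Theorem 1.** Let $0\le k\le n$ and $0\le\sigma\le1$.

**(a)** There is an explicit matrix $G_{\rm loc}$, applicable in $O(N\log p)$ operations and $O(N)$ storage, with the following property. If $G_0$ is a uniform preconditioner for $V_1^k$, embedded in $V_p^k$, then $G_0+G_{\rm loc}$ is a uniform preconditioner for $V_p^k$.

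**(b)** A $G_0$ applicable in $O(\#\mathcal T)$ operations exists if $0<\sigma<1$, or if $k\in\{0,n\}$, or if $\sigma=1$ and $\Omega$ is a domain. This covers the whole table.

**Corollary 2.** On a domain, consider the form $(\alpha\,du,dv)+(\beta u,v)$ on $V_p^k$, with elementwise constant coefficients between fixed positive bounds. Its Galerkin system can be solved to relative energy accuracy $\varepsilon$ in $O(N\log p\,\log\varepsilon^{-1})$ operations and $O(N)$ storage.

Here $\log p$ means $\log(p+1)$, and operations are counted in exact arithmetic. The tables for $G_{\rm loc}$ cost $O(p^n\log p)$, once. Part (b) uses a tree and a sparse matrix, both independent of $p$, whose assembly is not counted.

### Previous results

*Negative order.* Stevenson and van Venetië [SV] construct uniform preconditioners on all shape-regular meshes, and [SV2] attains linear cost on locally refined mesh hierarchies. In both, the degree is fixed. For the single layer operator on surfaces, the $p$-explicit bounds I know grow polylogarithmically [He]. For the EFIE, high-order dual bases have been constructed [HEAA], but I know of no proof of a bound uniform in $p$.

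*Positive order.* Schwarz methods with exact patch solves are uniform in $p$ for $H^1$ [SMPZ, LZ], for $H\Lambda^k$ by the bubble transform [FW], and for $H^\sigma$ in two dimensions [FMPR, KMR]; see also [FHMP]. The patch solves are expensive. The method of [FMPR] costs $O(p^4)$ per triangle, after an $O(p^6)$ setup.

*Cost.* Brubeck, Farrell, Kirby and Parker [BFKP] solve the problems of Corollary 2 with $O(p^6)$ operations and $O(p^4)$ storage per tetrahedron. They point out that no simplicial solver with $O(p^{n+1})$ operations and $O(p^n)$ storage is known. Pazner [Pa] proves low-order-refined equivalences on triangles for enlarged spaces that contain rational functions.

Theorem 1 gives uniformity in $p$ for negative orders and for the EFIE energy space. In all cases it reduces the cost to $O(p^n\log p)$ per element. Corollary 2 answers the complexity question of [BFKP] in the arithmetic model.

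## 2. Conventions

For a Hilbert couple $X_1\subset X_0$, the complex interpolation norm is a fixed multiple of

$$
\Big(\int_0^\infty t^{-2\sigma}K(t,u)^2\frac{dt}t\Big)^{1/2},\qquad K(t,u)^2=\inf_{w\in X_1}\|u-w\|_{X_0}^2+t^2\|w\|_{X_1}^2 .
$$

An elementwise $H\Lambda^k$ form is in $H\Lambda^k$ exactly when its traces match on the open interior facets and vanish on those in $\gamma$. We use the same definition, and the norms (1), on any union of elements with zero traces prescribed on some facets.

A *cochain map* is a linear map, defined in all form degrees, that commutes with $d$. From (1) and interpolation:

> The derivative $d$, and every $L^2$-bounded cochain map, is bounded in $\|\cdot\|_{(\sigma)}$.

For $k=0$, the norm $\|\cdot\|_{(0)}$ is the $L^2$ norm. For $k=n$ it is the dual norm of $H^1_{\partial\Omega\setminus\gamma}$, by Riesz representation. On a closed surface, let $d\varphi$ (with $\int\varphi=0$) and $u_H$ be the exact and harmonic parts of a 1-form $u$. Then

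$$
\|u\|_{(\sigma)}\simeq\|\varphi\|_{H^\sigma}+\|du\|_{H^{\sigma-1}}+\|u_H\|
$$

for $\sigma=0,1$, and hence for all $\sigma$. At $\sigma=\frac12$ this is the description of $H^{-1/2}(\mathrm{div})$ in [BC]. This justifies the table.

A *frame* for a normed space $Z$ is a linear surjection $F:\mathbb R^m\to Z$ with $\|u\|_Z\simeq\min\{|c|:Fc=u\}$. The square of this minimum is $u^\top(FF^\top)^{-1}u$, so $FF^\top$ is then a uniform preconditioner. We therefore construct frames.

## 3. Changing the Sobolev order on a simplex

In this section $n$ is arbitrary. Let $T=\{x:x_i>0,\ \sum x_i<1\}$ and $R\subset\{1,\dots,n\}$. We prescribe zero traces on the facets $x_i=0$ for $i\in R$.

Let $\mathcal P^k$ be the polynomial forms $\sum u_I\,dx^I$ with these boundary conditions. Thus $x_i$ divides $u_I$ for $i\in R\setminus I$. Let $\mathcal P_q^k$ be those with coefficients of degree at most $q$. Let $W^1$ be the closure of $\mathcal P^k$ in the componentwise $H^1(T)$ norm, and put $W^\sigma=[L^2,W^1]_\sigma$. Clearly $\|u\|_{(\sigma)}\lesssim\|u\|_{W^\sigma}$.

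The space $\mathcal P^k$ is dense in $H\Lambda^k$. To see this, extend $u$ by odd reflection in $x_i$, for $i\in R$, to a convex polytope. Approximate it there by polynomial forms in the graph norm, and take odd parts.

### 3.1 Commuting substitutes for the derivatives

Let $E=x\cdot\nabla$ act on coefficients, and let $\kappa$ be contraction with $x$. Then $d\kappa+\kappa d=E+k$. Define

$$
J_iv(x)=\int_0^1v(x_1,\dots,tx_i,\dots,x_n)\,dt,\qquad
\iota_iu=\begin{cases}-\,e_i\lrcorner u,&i\notin R,\\ -(1-J_i)(e_i\lrcorner u),&i\in R.\end{cases}
$$

Both $\kappa$ and $\iota_i$ map $\mathcal P^k$ to $\mathcal P^{k-1}$, and both are bounded in $L^2$ and in $H^1$. The operator $A_i=d\iota_i+\iota_id$ acts on the coefficient $u_I$ as

$$
-\partial_i\ \ (i\notin R),\qquad -\partial_i+x_i^{-1}\ \ (i\in R\setminus I),\qquad -\partial_i(1-J_i)\ \ (i\in R\cap I). \tag{2}
$$

It sends $x_i^q$ to $-a_qx_i^{q-1}$, where $a_q$ is $q$, $q-1$ or $q^2/(q+1)$ respectively. The $A_i$ commute with each other and with $d$. Set $A_0=\iota_0=0$.

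We claim that

$$
\|w\|_{H^1}\simeq\|w\|+\|Ew\|+\sum_i\|A_iw\|\qquad(w\in\mathcal P^k). \tag{3}
$$

Consider one coefficient $w$. The first case of (2) is trivial. In the third case, Minkowski's inequality gives $\|\partial_iJ_iw\|\le\frac23\|\partial_iw\|$, so $\|A_iw\|\simeq\|\partial_iw\|$.

In the second case, Hardy's inequality gives $\|A_iw\|\lesssim\|\partial_iw\|$. Conversely, the field $x-e_i$ is tangent to every facet except $x_i=0$. Integration by parts gives

$$
\operatorname{Re}\big((E+A_i)w,\ w/x_i\big)=\tfrac12\|w/x_i\|^2-\tfrac{n-1}2\int_T|w|^2/x_i .
$$

Hence $\|w/x_i\|\le2\|(E+A_i)w\|+(n-1)\|w\|$, which proves (3).

### 3.2 A functional calculus

Let $f(\ell_0,\dots,\ell_n)$ be holomorphic on $\{\operatorname{Re}\ell_i>0\text{ for all }i\}$ and positively homogeneous of degree $m\in\mathbb C$. For $\operatorname{Re}\beta>0$ and $\operatorname{Re}(\beta+m)>0$, define on $\mathcal P^k$

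$$
[f]_\beta=\Gamma(E+\beta+m)\;f(1,1+A_1,\dots,1+A_n)\;\Gamma(E+\beta)^{-1}.
$$

The middle factor is a terminating Taylor series. The outer factors are diagonal on monomials. Since $A_i$ and $d$ lower the degree by one,

$$
[f_1]_{\beta+m_2}[f_2]_\beta=[f_1f_2]_\beta,\qquad[\ell_i]_\beta=E+\beta+A_i,\qquad d[f]_\beta=[f]_{\beta+1}d, \tag{4}
$$

where $m_2$ is the degree of $f_2$. Moreover, $[f]_\beta$ preserves $\mathcal P_q^k$ and acts as a scalar on $\mathcal P_q^k/\mathcal P_{q-1}^k$.

**Lemma 3.** If $\operatorname{Re}m=0$ and $\operatorname{Re}\beta>(n+1)/2$, then $\|[f]_\beta u\|\le\sup|f|\,\|u\|$.

*Proof.* We treat one coefficient $u$. On $L^2(0,\infty)$, consider the three families of operators that send $v$ to

$$
v(x+t),\qquad\frac x{x+t}\,v(x+t),\qquad\partial_x\big[x\,(Jv)(x+t)\big].
$$

(The weight in the second is the one used in [MS].) They are strongly continuous contraction semigroups. For the third, note that it acts on $Jv$ by translation, and use the classical identity $\|v\|=\|v-Jv\|=\|x(Jv)'\|$.

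On the admissible polynomials, they equal $e^{-tA_i}$ in the three cases of (2). In each case the value at $x$ depends only on $v|_{(0,x+t]}$.

Let $S_i$ be the semigroup belonging to $A_i$, and let $S_0$ be translation in a new variable $x_0$. On $L^2(\mathbb R_+^{n+1})$ put

$$
S(t)=S_0(t_0+\dots+t_n)\otimes S_1(t_1)\otimes\dots\otimes S_n(t_n),\qquad t\in\mathbb R_+^{n+1}.
$$

By Sz.-Nagy's dilation theorem, each $S_i$ is a compression of a unitary group. So $S$ is a compression of a unitary representation of $\mathbb R^{n+1}$. For $\rho\in L^1(\mathbb R_+^{n+1})$ with Laplace transform $\hat\rho$, it follows that $\|\int\rho(t)S(t)\,dt\|\le\sup|\hat\rho|$.

Let $\mathcal C=\{(x_0,x):x_0>1,\ x/x_0\in T\}$. The values of $S(t)U$ on $\mathcal C$ depend only on $U|_{\mathcal C}$. Therefore

$$
\Big\|\int\rho(t)S(t)U\,dt\Big\|_{L^2(\mathcal C)}\le\sup|\hat\rho|\;\|U\|_{L^2(\mathcal C)}. \tag{5}
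$$

For $0<\epsilon<1$ let $f_\epsilon(\ell)=f(\ell+\epsilon\mathbf 1)\prod_i(1+\epsilon\ell_i)^{-2}$. By Laplace inversion, $f_\epsilon=\hat\rho_\epsilon$ with $\rho_\epsilon$ exponentially decaying. Also $\sup|f_\epsilon|\le\sup|f|$.

With $u_q$ the homogeneous parts of $u$, take

$$
U=x_0^{-\beta}u(x/x_0)=\sum_q\frac{u_q(x)}{\Gamma(q+\beta)}\int_0^\infty\tau^{q+\beta-1}e^{-\tau x_0}\,d\tau .
$$

The operator $\int\rho_\epsilon S\,dt$ sends $e^{-\tau x_0}u_q$ to

$$
e^{-\tau x_0}\sum_{|\alpha|\le q}\frac{\partial^\alpha f_\epsilon(\tau\mathbf 1)}{\alpha!}A^\alpha u_q,
$$

where the derivatives are in $\ell_1,\dots,\ell_n$. As $\epsilon\to0$, we have $\partial^\alpha f_\epsilon(\tau\mathbf 1)\to\tau^{m-|\alpha|}\partial^\alpha f(\mathbf 1)$. Cauchy's estimates bound these derivatives by a multiple of $\tau^{-|\alpha|}$. By dominated convergence, $\int\rho_\epsilon SU\,dt$ tends pointwise to

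$$
x_0^{-\beta-m}\,([f]_\beta u)(x/x_0).
$$

Apply Fatou's lemma to (5), and cancel the finite factor $\int_1^\infty x_0^{n-2\operatorname{Re}\beta}dx_0$. ∎

Suppose now that $\operatorname{Re}m=-1$ and $\operatorname{Re}\beta\ge n+2$. By (4), Lemma 3 bounds $(E+\beta+m+A_i)[f]_\beta$ for $i=0,\dots,n$. Using $\operatorname{Re}(Ew,w)\ge-\frac n2\|w\|^2$ and (3), we obtain

$$
\|[f]_\beta u\|_{H^1}\lesssim|\beta+m|\,\sup_\ell\big(|\ell|\,|f(\ell)|\big)\,\|u\|. \tag{6}
$$

### 3.3 The isomorphism

Fix $\nu=n+2$ and $g(\ell)=(\sum_{i=0}^n\sqrt{\ell_i})^2$. Since $|\arg\sqrt{\ell_i}|<\pi/4$, we have $\operatorname{Re}g>0$ and $|g|\simeq|\ell|$.

Each monomial in the expansion of $(\sum\sqrt{\ell_i})^{n+2}$ is divisible by some $\ell_i$. Grouping the monomials accordingly gives

$$
1=\sum_{i=0}^n\ell_i\,r_i(\ell),
$$

with $r_i$ holomorphic, homogeneous of degree $-1$, and $|r_i|\lesssim|\ell|^{-1}$.

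**Theorem 4.** For $0\le\sigma\le1$, the operator

$$
Q_\sigma=[g^{-\sigma}]_\nu=\Gamma(E+\nu-\sigma)\Big(1+\sum_{i=1}^n\sqrt{1+A_i}\Big)^{-2\sigma}\Gamma(E+\nu)^{-1}
$$

maps every $\mathcal P_q^k$ onto itself, and $\|Q_\sigma u\|_{W^\sigma}\simeq\|u\|$ for all $u\in\mathcal P^k$.

*Proof.* Consider $Q_z$ and $Q_z^{-1}=[g^z]_{\nu-z}$ for $0\le\operatorname{Re}z\le1$. For $\operatorname{Re}z=0$, both are bounded in $L^2$ by Lemma 3. For $\operatorname{Re}z=1$, estimate (6) shows that $Q_z:L^2\to W^1$ is bounded. Also

$$
Q_z^{-1}=\sum_i[g^zr_i]_{\nu-z+1}\,(E+\nu-z+A_i)
$$

is then bounded from $W^1$ to $L^2$. All these bounds are $O(e^{C|\operatorname{Im}z|})$.

Apply Stein's interpolation theorem on the finite-dimensional space $\mathcal P_q^k$. It gives $\|Q_\sigma u\|_{\sigma,q}\simeq\|u\|$ uniformly in $q$, where $\|\cdot\|_{\sigma,q}$ interpolates between the $L^2$ and $H^1$ norms on $\mathcal P_q^k$.

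Now fix $u$ and let $q\to\infty$. Since $\mathcal P^k$ is dense in $W^1$, the discrete $K$-functionals decrease to that of $(L^2,W^1)$. Hence $\|Q_\sigma u\|_{\sigma,q}\to\|Q_\sigma u\|_{W^\sigma}$. ∎

### 3.4 A homotopy and a frame

The local finite element space $V_p^k(T)$ consists of the $u\in\mathcal P_p^k$ whose part of degree $p$ is killed by $\kappa$. It contains $\mathcal P_{p-1}^k$, so every $[f]_\beta$ preserves it.

Both $\kappa$ and $\iota_i$ map $V_p^k(T)$ to $V_p^{k-1}(T)$. For $\iota_i$, give $x^\alpha dx^I$ the weight $\alpha+1_I$. The operator $\kappa$ preserves weights and anticommutes with $e_i\lrcorner$. On forms of a fixed weight, $\iota_i$ is a multiple of $e_i\lrcorner$. Thus $\iota_i$ preserves $\ker\kappa$.

**Lemma 5.** There is an operator $B$, independent of $p$ and zero on 0-forms, such that:

1. $B$ is bounded in $L^2$, and from $\mathcal H^\sigma$ to $W^\sigma$;
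2. $BV_p^k(T)\subset V_p^{k-1}(T)$;
3. $dB+Bd=I-\pi$, where $\pi=0$ for $k\ge1$, and $\pi u$ is constant for $k=0$.

*Proof.* On $k$-forms put $M_i=[r_i]_{\nu+k}$. By (4), (6) and density, the $M_i$ are cochain maps, bounded from $L^2$ to $W^1$. Since $M_i(a+db)=M_ia+dM_ib$, they are also bounded from $\mathcal H^0$ to $L^2$. Hence they are bounded from $\mathcal H^\sigma$ to $W^\sigma$.

By (4),

$$
I=\sum_i(E+k+\nu-1+A_i)M_i=dP+Pd+C,
$$

where

$$
P=\sum_i(\kappa+\iota_i)M_i,\qquad C=(\nu-1)\sum_iM_i .
$$

The cochain map $C$ is compact in $L^2$. On $\mathcal P_q^k/\mathcal P_{q-1}^k$ it is the scalar

$$
\frac{\nu-1}{q+k+\nu-1}. \tag{7}
$$

For $k\ge1$ this scalar differs from 1. So $I-C$ maps $\mathcal P^k$ onto itself and has dense range in $L^2$. By the Fredholm alternative it is invertible in $L^2$.

For $k\ge1$ put $B=P(I-C)^{-1}=P+P(I-C)^{-1}C$. The second expression gives property 1, and the first gives properties 2 and 3. For $k=0$, the function $u-Bdu$ is closed, hence constant. ∎

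Note that $\pi=I-Bd$ on 0-forms is bounded in every $\mathcal H^\sigma$, in particular in $L^2$.

Let $Z^k$ map coefficient vectors to $Q_\sigma(v+\kappa\eta)$, where $v\in\mathcal P_{p-1}^k$ and $\eta\in\mathcal P_{p-1}^{k+1}$ are expanded in $L^2$-orthonormal bases.

**Lemma 6.** The map $(c,c')\mapsto Z^kc+dZ^{k-1}c'$ is a frame for $(V_p^k(T),\|\cdot\|_{(\sigma)})$.

*Proof.* For $u\in V_p^k(T)$ put

$$
\eta=\frac{p+k+\nu-1}{(\nu-1)(p+k)}\,dCu .
$$

Then $\|\eta\|\lesssim\|u\|$. By (7) and $d\kappa+\kappa d=E+k$, the forms $\kappa\eta$ and $u$ have the same part of degree $p$. So $(v,\eta)\mapsto v+\kappa\eta$ is a frame in the $L^2$ norm. By Theorem 4, $Z^k$ is a frame in the $W^\sigma$ norm.

Finally, write $u=(Bdu+\pi u)+dBu$ and use Lemma 5. ∎

## 4. Stars

For a nonempty face $f$ of $\mathcal T$, let $\omega_f$ be the union of the elements containing $f$. Let $\Sigma_f$ be the set of facets in $\gamma$ that contain $f$.

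Define $V_p^k(\omega_f)$ and the scale $X_f^\sigma$ on $\omega_f$, with zero traces on $\Sigma_f$. Norms on stars are always taken after pulling back to a complex of regular unit simplices. Only finitely many such reference stars occur.

We decompose a star by sweeping through its elements, an idea also used in [EV, CV]. Given an ordering $T_1,\dots,T_m$, let $R_j$ be the set of vertices of $T_j$ whose opposite facet lies in $\Sigma_f$ or in an earlier element. Then $R_j\cap f=\emptyset$. We can choose the ordering so that

$$
\text{no earlier element, and no facet in }\Sigma_f,\text{ contains }R_j. \tag{8}
$$

Indeed, the link of $f$ is empty, or a sphere or ball of dimension at most two, and is therefore shellable. If $\Sigma_f=\emptyset$, then (8) is the definition of a shelling.

Otherwise $\Sigma_f$ corresponds to the whole boundary of the link, and we reverse a shelling. In a shelling of a disc, each triangle after the first is attached along one edge or along two. That edge, or the common vertex of the two, becomes interior, so it lies in no later triangle and no boundary edge. This is (8) for the reversed order. Paths and points are immediate. This is the only use of $n\le3$.

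Identify $T_j$ with $T$, placing a vertex of $f$ at the origin, and impose the boundary conditions given by $R_j$.

**Lemma 7.** There is a cochain isomorphism $\mathcal E:\bigoplus_jH\Lambda(T_j)\to H\Lambda(\omega_f)$ such that $\mathcal E$ and $\mathcal E^{-1}$ are $L^2$-bounded. It consists of affine pullbacks and maps $\bigoplus_jV_p^k(T_j)$ onto $V_p^k(\omega_f)$.

*Proof.* On the elements containing $R_j$, define a continuous piecewise affine map $\Phi_j$ into $T_j$. It fixes the vertices of $T_j$. It sends all other vertices to points in general position in the face of $T_j$ opposite $f\cup R_j$. It is therefore nondegenerate on each element.

Put $\mathcal E_ju=\Phi_j^*u$ on these elements, and zero elsewhere. A facet of one of these elements that does not contain $R_j$ is opposite some $y\in R_j$. It is mapped into the facet of $T_j$ opposite $y$, where $u$ has zero trace. By (8), $\mathcal E_ju$ is thus conforming and has zero trace on $\Sigma_f$. This holds first for polynomial $u$, and then in general by density.

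Moreover, $\mathcal E_ju$ equals $u$ on $T_j$ and vanishes on earlier elements. So $\mathcal E(u_j)_j=\sum_j\mathcal E_ju_j$ is inverted by the recursion

$$
u_j=\Big(u-\sum_{i<j}\mathcal E_iu_i\Big)\Big|_{T_j}.
$$

The form in parentheses vanishes on the earlier elements, so $u_j$ has the required zero traces. All steps commute with $d$, are $L^2$-bounded, and preserve the finite element spaces. ∎

Transporting Lemmas 5 and 6 by $\mathcal E$, we obtain:

- a homotopy $B_f$ on each star, bounded in $L^2$ and in $X_f^\sigma$, with properties 2 and 3 of Lemma 5;
- a frame $F_y^k$ for $(V_p^k(\omega_y),X_y^\sigma)$ at each vertex $y$.

## 5. A partition of unity that preserves the degree

Let $\lambda_y$ be the hat function of the vertex $y$. Define a flow $\Psi_t$ on each element by

$$
\lambda_y\circ\Psi_t=e^t\lambda_y/\Delta_t,\qquad\lambda_{y'}\circ\Psi_t=\lambda_{y'}/\Delta_t\ \ (y'\ne y),\qquad\Delta_t=1+(e^t-1)\lambda_y .
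$$

It maps each face onto itself, and fixes pointwise the faces that do not contain $y$. Let $\mathcal L_y=\frac{d}{dt}\Psi_t^*|_{t=0}$, and on $k$-forms put

$$
K_y=\lambda_y+\frac1{p+k}\mathcal L_y .
$$

On each element, $V_p^k$ is spanned by the forms $\lambda^\alpha\phi_e$, where $|\alpha|=p-1$ and $\phi_e$ is the Whitney form of a $k$-face $e$. With $\mu=\alpha_y+1_e(y)$,

$$
\Psi_t^*(\lambda^\alpha\phi_e)=e^{t\mu}\Delta_t^{-p-k}\lambda^\alpha\phi_e,
\qquad\text{so}\qquad K_y(\lambda^\alpha\phi_e)=\frac{\mu}{p+k}\,\lambda^\alpha\phi_e .
$$

Thus $K_y$ preserves $V_p^k$, and $\sum_yK_y=I$. For $k=0$ this is the decomposition of Diening, Storn and Tscherpel [DST], who proved its $L^2$ stability.

For $y\in f$, let $Y_{f,y}^\sigma$ be defined like $X_f^\sigma$, with zero traces also on the facets opposite $y$.

**Lemma 8.** $\|K_yu\|_{Y_{f,y}^\sigma}\lesssim\|u\|_{X_f^\sigma}$ for all $u\in V_p^k(\omega_f)$.

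*Proof.* Multiplication by $\lambda_y$ is bounded from $X^\sigma$ to $Y^\sigma$. This is clear for $\sigma=1$. For $\sigma=0$ use $\lambda_y\,db=d(\lambda_yb)-d\lambda_y\wedge b$.

Normalize $\|u\|_{X^\sigma}=1$ and let $w(t)=\Psi_t^*u-u$. For real $|t|\le\frac12$, the map $\Psi_t^*-I$ is an $L^2$-bounded cochain map from $X$ to $Y$. Hence $\|w(t)\|_{Y^\sigma}\le C_0$.

The function $w$ extends holomorphically to complex $|t|\le\frac12$, where $|\Delta_t|\ge\frac13$. On a fixed complex ball, a polynomial of degree $p$ and its gradient are bounded by $C^p$ times its $L^2$ norm on an element. Also $\|u\|\le C^p\|u\|_{X^0}$, as one sees by testing $u=a+db$ against $u$ times the element bubble. So $\|w(t)\|_{Y^\sigma}\le C_1^p$ on the whole disc.

Apply the two-constants theorem to the subharmonic function $\log\|w(t)\|_{Y^\sigma}$ on each half disc. It gives

$$
\|w(t)\|_{Y^\sigma}\le C_0\,e^{Cp|\operatorname{Im}t|}\qquad(|t|\le\tfrac14).
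$$

Cauchy's formula on $|t|=1/(4p)$ now yields $\|\mathcal L_yu\|_{Y^\sigma}=\|w'(0)\|_{Y^\sigma}\lesssim p$. ∎

## 6. The global frame

Let $h_y=\operatorname{diam}\omega_y$ and $h=\sum_yh_y\lambda_y$. For a $k$-form put

$$
|||u|||_\sigma^2=\sum_yh_y^{\,n-2k-2\sigma}\|u\|_{X_y^\sigma}^2 .
$$

For $k$-forms $u$ and $v_y\in Y^1_{y,y}$, the latter extended by zero,

$$
\Big\|\sum_yv_y\Big\|_{(\sigma)}^2\lesssim\sum_yh_y^{\,n-2k-2\sigma}\|v_y\|_{Y_{y,y}^\sigma}^2, \tag{9}
$$

$$
\sum_yh_y^{\,n-2k+2-2\sigma}\|u\|_{X_y^\sigma}^2\lesssim\|u\|_{(\sigma)}^2. \tag{10}
$$

For $\sigma=0,1$, these follow from (1), finite overlap and $h_y\lesssim1$, because the squared $L^2$ norm of a $k$-form scales like $h_y^{n-2k}$. The general case follows by interpolation. For Whitney forms, equivalence of norms in finite dimensions gives

$$
|||u|||_\sigma\simeq\|h^{-\sigma}u\|. \tag{11}
$$

In the next statement we allow $p=\infty$, meaning $V_\infty^k=H\Lambda^k$ and $K_y=\lambda_y$.

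**Proposition 9.** There is a local, locally $L^2$-bounded cochain map $\Pi:H\Lambda^k\to V_1^k$, and there are operators $H_p:V_p^k\to V_p^{k-1}$, such that for $u\in V_p^k$

$$
u=\Pi u+H_p\,du+dH_pu,\qquad|||H_pu|||_\sigma\lesssim\|u\|_{(\sigma)} .
$$

*Proof.* We use the Čech–de Rham argument [BT]. A $j$-cochain $c$ assigns to each $j$-face a form $c_{y_0\dots y_j}\in V_p(\omega_{y_0\dots y_j})$, alternating in the indices. Let $\delta$ be the alternating sum of restrictions, and let $D=\delta+(-1)^jd$. Identify a global form with the 0-cochain of its restrictions. Put

$$
(\mathcal Kc)_{y_1\dots y_j}=\sum_yK_yc_{yy_1\dots y_j}\ \ (j\ge1),\qquad(\mathcal Bc)_f=(-1)^jB_fc_f,
$$

with $\mathcal K=0$ for $j=0$. The operators

$$
\Xi=I-D\mathcal K-\mathcal KD,\qquad\Theta=I-D\mathcal B-\mathcal BD
$$

commute with $D$.

Since $\sum K_y=I$ on each element, $\delta\mathcal K+\mathcal K\delta=I$ for $j\ge1$. There $\Xi=\pm(d\mathcal K-\mathcal Kd)$, which lowers $j$. For $j=0$, $\Xi c$ is the global form $\sum K_yc_y$. So $\Xi^{n+1}$ maps all cochains to global forms, and fixes global forms.

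Similarly, $\Theta=\pi-\delta\mathcal B-\mathcal B\delta$ lowers any positive form degree, and equals $\pi$ in form degree zero. So $\Theta^{n+1}$ maps into cochains of constants.

On global forms define

$$
\Pi=\Xi^{n+1}\Theta^{n+1},\qquad H_p=\Xi^{n+1}\mathcal B\,(I+\Theta+\dots+\Theta^n).
$$

Then $I-\Pi=dH_p+H_pd$.

To identify $\Pi$, let $c$ be a $k$-cochain of constants. For a closed form $v$ we have $dK_yv=d\lambda_y\wedge v$. Hence

$$
\Xi^{n+1}c=\pm\sum c_{y_0\dots y_k}\,K_{y_0}(d\lambda_{y_1}\wedge\dots\wedge d\lambda_{y_k}).
$$

The expression $\mathcal L_{y_0}d\lambda_{y_i}=-d(\lambda_{y_0}\lambda_{y_i})$ is symmetric in $y_0$ and $y_i$, while $c$ is alternating. So the Lie derivative terms cancel, and the sum is a Whitney form independent of $p$. The operator $\Theta$ is also independent of $p$, and it is locally $L^2$-bounded. This proves the claims about $\Pi$.

Finally, $d$, $\delta$, $\mathcal B$ and $\mathcal K$ couple only neighbouring faces. They are bounded in the reference norms $X_f^\sigma$, by §4 and Lemma 8. So $\|H_pu\|_{X_y^\sigma}$ is controlled by the norms $\|u\|_{X_{y'}^\sigma}$ at boundedly many nearby vertices $y'$. Now use (10). ∎

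Define

$$
L^kc=\sum_yh_y^{\,\sigma+k-n/2}\,K_yF_y^kc_y,\qquad
\boxed{\,G_{\rm loc}=L^k(L^k)^\top+(dL^{k-1})(dL^{k-1})^\top\,}
$$

with the second term absent for $k=0$.

**Proof of the uniformity in Theorem 1(a).** By (9) and Lemma 8, $\|L^kc\|_{(\sigma)}\lesssim|c|$. The same bound holds for $dL^{k-1}$.

Every $v\in V_p^k$ equals $\sum_yK_y(v|_{\omega_y})$. Therefore

$$
v=L^kc\quad\text{for some }c\text{ with }|c|\lesssim|||v|||_\sigma. \tag{12}
$$

Apply (12) to $H_p\,du$ and to $H_pu$ in Proposition 9. This gives

$$
u=\Pi u+L^kc+dL^{k-1}c',\qquad\|\Pi u\|_{(\sigma)}+|c|+|c'|\lesssim\|u\|_{(\sigma)} .
$$

So $(G_0^{1/2},L^k,dL^{k-1})$ is a frame for $V_p^k$. ∎

## 7. The lowest order: proof of Theorem 1(b)

If $(k,\sigma)$ is $(0,0)$ or $(n,1)$, the norm is the $L^2$ norm and $G_0$ is diagonal. If $(k,\sigma)=(n,0)$, take the preconditioner of [SV, §3] for $s=1$, which has linear cost. For the other cases we use an auxiliary hierarchy, in the spirit of [HX].

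Fix a triangulation of $\Omega$, and let $\mathcal T^j$ be its uniform refinements, of mesh size $\simeq2^{-j}$. We need spaces $S_j^k\subset H\Lambda^k$ of piecewise linear forms on $\mathcal T^j$, with local $L^2$-stable bases, such that:

**(M1)** $\|\sum_j\psi_j\|_{(\sigma)}^2\lesssim\sum_j4^{j\sigma}\|\psi_j\|^2$ for $\psi_j\in S_j^k$.

**(M2)** Every $u$ equals $\sum_j(\psi_j+d\varphi_j)$, with $\psi_j\in S_j^k$, $\varphi_j\in S_j^{k-1}$ and $\sum_j4^{j\sigma}(\|\psi_j\|^2+\|\varphi_j\|^2)\lesssim\|u\|_{(\sigma)}^2$.

*The case $\sigma=1$.* Take forms with continuous piecewise linear coefficients that vanish on $\gamma$. For $k=0$, (M1) and (M2) are the classical multilevel characterization of $H^1_\gamma$ [Os, DS]. On a domain, they follow for all $k$ from the stable regular decomposition $u=\psi+d\varphi$, where the coefficients of $\psi$ and $\varphi$ lie in $H^1_\gamma$ [CM].

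*The case $0<\sigma<1$.* Take Whitney forms. Then (M1) follows by the $J$-method from $\|\psi_j\|_{(0)}+2^{-j}\|\psi_j\|_{(1)}\lesssim\|\psi_j\|$.

For (M2), apply Proposition 9 on $\mathcal T^j$, and call the resulting cochain map $\Pi_j$. With $p=\infty$ and $\sigma=1$, the proposition gives $\|u-\Pi_ju\|_{(0)}\lesssim2^{-j}\|u\|_{(1)}$. Since $\Pi_j$ is bounded in $\mathcal H^0$, we get $\|u-\Pi_ju\|_{(0)}\lesssim K(2^{-j},u)$. So the forms $u_j=(\Pi_j-\Pi_{j-1})u$, with $\Pi_{-1}=0$, sum to $u$ and satisfy

$$
\sum_j4^{j\sigma}\|u_j\|_{(0)}^2\lesssim\|u\|_{(\sigma)}^2 .
$$

Write $u_j=a+db$ nearly optimally in (1). Proposition 9 on $\mathcal T^j$ with $p=1$ gives

$$
u_j=(\Pi_ja+H_1du_j)+d(\Pi_jb+H_1u_j).
$$

By the proposition and (11), both with $\sigma=0$, the two Whitney forms in parentheses have $L^2$ norm $\lesssim\|u_j\|_{(0)}$. This proves (M2).

*Truncation.* Build a tree of cells from $\mathcal T^0$ by subdividing a cell $\tau$ whenever $\operatorname{diam}\tau>\eta\min_\tau h$. Here $\eta>0$ is small and fixed.

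The function $h$ is uniformly Lipschitz. So each leaf has diameter $\simeq h$ and meets $O(1)$ elements of $\mathcal T$. The tree therefore has $O(\int_\Omega h^{-n})=O(\#\mathcal T)$ cells.

Call a basis function of level $j$ *coarse* if all level-$j$ cells of its support are in the tree. For every other basis function, $2^{-j}\lesssim h$ on its support. Let $\mathcal S^k$ be the synthesis operator of the coarse basis functions, normalized to have $L^2$ norm $2^{-j\sigma}$.

Let $u\in V_1^k$. Split $\sum\psi_j=\psi^c+\psi^r$ in (M2) into its coarse part and the rest. Split $\sum\varphi_j$ in the same way. Since $\sum_{2^{-j}\lesssim h}4^{-j\sigma}\lesssim h^{2\sigma}$, the pointwise Cauchy–Schwarz inequality gives

$$
\|h^{-\sigma}\psi^r\|+\|h^{-\sigma}\varphi^r\|\lesssim\|u\|_{(\sigma)} .
$$

Proposition 9 on $\mathcal T$ gives

$$
u=\Pi\psi^c+d\Pi\varphi^c+(\Pi\psi^r+H_1du)+d(\Pi\varphi^r+H_1u).
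$$

By (11) and the locality of $\Pi$, both forms in parentheses have $|||\cdot|||_\sigma\lesssim\|u\|_{(\sigma)}$. Together with (12) and (M1), this shows that

$$
(\Pi\mathcal S^k,\ d\Pi\mathcal S^{k-1},\ L^k,\ dL^{k-1}),\qquad\text{taken with }p=1,
$$

is a frame for $V_1^k$.

To apply $\mathcal S^k$, pass linear polynomials down the tree. Applying $\Pi$ to a form that is linear on each leaf is a sparse matrix product. So the frame and its transpose cost $O(\#\mathcal T)$. ∎

## 8. Cost

We use three standard facts.

1. For fixed $n$, products and powers of power series truncated at degree $O(p)$ cost $O(p^n\log p)$. This follows from Kronecker substitution, the FFT and Newton iteration [GG].
2. A univariate Taylor shift costs $O(p\log p)$. After scaling by factorials, it is one convolution.
3. Converting a univariate Jacobi expansion to monomials costs $O(p\log p)$ [BSS].

These algorithms use linear storage, and their linear steps have transposes of the same cost.

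On each element, store a form by its monomial coefficients. Then $d$, $\kappa$ and $K_y$ cost $O(p^n)$. We check that each remaining step of $L^k$ costs $O(p^n\log p)$.

*Affine pullbacks.* An invertible affine map is a product of boundedly many permutations, scalings, translations and shears. A translation or shear amounts to $O(p^{n-1})$ Taylor shifts.

*The operator $Q_\sigma$.* By (2), a diagonal rescaling of the monomials turns every $A_i$ into an index shift. So $Q_\sigma$ is a diagonal scaling, followed by one convolution, followed by another diagonal scaling. The kernel consists of the Taylor coefficients of $(1+\sum_i\sqrt{1+\xi_i})^{-2\sigma}$.

*Orthonormal bases.* For the coefficient $u_I$, put $w=\prod_{i\in R\setminus I}x_i$. Use $w$ times the Jacobi (Dubiner) polynomials for the weight $w^2$. With $\rho=x_1+\dots+x_n$ and $x'=(x_1,\dots,x_{n-1})$, these have the form

$$
\rho^{\deg\phi}\,\phi(x'/\rho)\,P_m(2\rho-1).
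$$

Here $\phi$ is a Jacobi polynomial on the $(n-1)$-simplex, and $P_m$ is a univariate Jacobi polynomial whose parameters depend on $\deg\phi$.

For each $\phi$, convert the sum over $m$ to powers of $\rho$. For each total degree, convert the sum over $\phi$ recursively. Then substitute $\rho=\sum x_i$. The cost $c_n$ satisfies $c_n\le(p+1)c_{n-1}+O(p^n\log p)$.

*Output in the Bernstein–Whitney basis.* Let $u_p$ be the part of $u$ of degree $p$. Write $u=v+\kappa\,du_p/(p+k)$, where $v$ has degree at most $p-1$. Constant forms and their images under $\kappa$ are Whitney forms, so this gives $u=\sum_eu_e\phi_e$ with $\deg u_e\le p-1$.

Convert each $u_e$ to a homogeneous polynomial in the barycentric coordinates, again by shears. The basis of [AFW] consists of the $\lambda^\alpha\phi_e$ with $\alpha_y=0$ for $y<\min e$. Any other term reduces to basis elements by one use of the identity

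$$
\sum_i(-1)^i\lambda_{y_i}\phi_{y_0\dots\widehat{y_i}\dots y_{k+1}}=0,
$$

with $y_0=\min\operatorname{supp}\alpha$.

Each star needs boundedly many of these steps. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** The monomial Gram matrix $\int_Tx^{\alpha+\alpha'}$ depends only on $\alpha+\alpha'$, so it is applied by one convolution. The Galerkin matrix can thus be applied in $O(N\log p)$ operations. By Theorem 1, preconditioned conjugate gradients needs $O(\log\varepsilon^{-1})$ steps. ∎

## 9. Scope

The fast algorithm passes through monomial coefficients. I do not claim that it is stable in fixed floating-point precision, and I report no experiments. The condition number bound does not depend on how $G_{\rm loc}$ is applied. Its finitely many reference matrices can instead be precomputed in high precision and applied at $O(p^{2n})$ cost per element.

Variable degrees, anisotropic meshes, mixed boundary conditions and continuous trial functions in negative norms are not covered.
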